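\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tex}{T_{\mathrm{ex}}}

\title{Asymptotic Profiles without Compactness:\\
Homogeneous Flows at the Critical Sobolev Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the extinction behavior of the flow $\partial_tu^{q-1}=\Delta_pu$ on $\R^n$, where $1<p<n$ and $q=np/(n-p)$. For $p=2n/(n+2)$ this is the $L^2$-gradient flow of the $p$-Dirichlet energy, in the only case where this energy is coercive on the whole space. Translations and dilations then destroy the compactness on which the theory of asymptotic profiles relies. We prove that, nevertheless, every nonnegative energy solution converges to a single Aubin--Talenti function after rescaling its amplitude, and we give an explicit rate. No symmetry, decay, or energy threshold is assumed. The main tool is a one-sided \L{}ojasiewicz inequality near sums of arbitrarily many bubbles, which is obtained by comparing with their pointwise maximum.

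Since the proof uses neither conformal invariance nor reflections, it also applies to anisotropic energies.
\end{abstract}

\section{Introduction}

We investigate how nonnegative solutions of the critical flow
\begin{equation}\label{CF}\tag{CF}
\begin{cases}
\partial_tu^{q-1}-\Delta_pu=0&\text{in }(0,\infty)\times\R^n,\\
u(0)=f
\end{cases}
\end{equation}
vanish. Here $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ with $1<p<n$, and $q=np/(n-p)$ is the Sobolev exponent (see Section~\ref{sec:setup} for the notion of solution).

Several well-studied equations are of this form. For $q=2$ one obtains the singular $p$-Laplacian evolution
\[
\partial_tu-\Delta_pu=0,\qquad p=\frac{2n}{n+2},\quad n\ge3,
\]
which is the gradient flow of $J(u)=\frac1p\int|\nabla u|^p$ in $L^2(\R^n)$. For $p=2$ one obtains the fast diffusion equation
\[
\partial_t\rho-\Delta\rho^{\frac{n-2}{n+2}}=0,\qquad\rho=u^{q-1},
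\]
which describes the Yamabe flow of conformally flat metrics. For general $p$, the volume-normalized version of \eqref{CF} is known as the $p$-Sobolev flow \cite{KMN}.

Solutions of \eqref{CF} vanish at a finite time $\tex$. The question is whether they have an \emph{asymptotic profile}, that is, whether $u(t)/a(t)$ has a nonzero limit as $t\to\tex$ for a suitable scalar function $a$. On bounded domains and for subcritical exponents this subject goes back to \cite{BH,SV}, and to \cite{ACDM} for the total variation flow. Bungert and Burger \cite{BB} developed it for arbitrary homogeneous convex functionals on a Hilbert space. In their theory \emph{coercivity} gives the extinction rate, and strong accumulation points of the rescaled solution are eigenfunctions. The existence of such points has to come from \emph{compactness}, which they describe as seemingly unavoidable. They also ask when the profile is a ground state.

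On $\R^n$, scaling shows that $J$ is coercive in $L^2$ only for $p=2n/(n+2)$, and then the embedding is not compact. The same holds for the whole family \eqref{CF}. A priori, the rescaled solution may concentrate, spread out, drift away, or split into several bubbles.

For $p=2$, del Pino and S\'aez \cite{dPS} proved that none of this happens for suitably decaying data. Like the earlier work of Ye \cite{Ye}, their proof lifts the equation to the sphere and uses conformal reflections. Rates were obtained in \cite{CFM,FG,DK}, and the fractional analogue, which is also conformally invariant, was treated in \cite{JX}. For $p\ne2$ there is no Kelvin transform. The positive stationary states of finite energy are classified \cite{DMMS,Vet,Sci,CFR}, and there are stability estimates near \emph{one} bubble \cite{FN,FZ,LZ,CG}. Radial solutions of the $p$-Laplacian evolution can be related to fast diffusion by a change of variables \cite{ISV}. For general data and $p\neq2$, however, we are not aware of any result which gives even one strong accumulation point.

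\subsection{Main Contributions and Outline}

Our \emph{main result}, Theorem~\ref{thm:main}, settles the question for all $1<p<n$. For every nontrivial nonnegative energy solution there is one Aubin--Talenti function $U_*$ with
\[
\big\Vert (u(t)/a(t))^{q/2}-U_*^{q/2}\big\Vert_{L^2}\le C(\tex-t)^\gamma,
\qquad a(t)=\Big(\frac{q-p}{q-1}(\tex-t)\Big)^{\frac1{q-p}},
\]
for all $\gamma$ below an explicit number $\gamma_*>0$. The convergence also holds in the energy space. In particular, the profile exists, is unique, and is always a ground state. For $q=2$ this applies to every nonnegative $f\in L^2(\R^n)\setminus\{0\}$.

The result follows from Theorem~\ref{thm:loj}. It says that the energy of a nonnegative function near $k$ bubbles exceeds $k$ times the energy of a bubble by at most a multiple of the dissipation. The strategy of excluding bubbles through such an inequality is due to Brendle \cite{Bre}, who used it for the Yamabe flow. There, as in the work of Bahri and Coron \cite{BC}, one expands the energy of a \emph{sum} of bubbles, which is well adapted to a linear operator. We use the \emph{maximum} of the bubbles instead. The lattice property of the energy then gives the sign of the interaction for every $p$, without computing it. To compare the solution with this maximum we expand the energy around the solution itself, in the weighted spaces of \cite{FN,FZ}. As in \cite{Aka}, keeping track of the constant yields the rate predicted by linearization.

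Section~\ref{sec:setup} fixes the setting. Sections~\ref{sec:bubbles} and~\ref{sec:linear} treat the ground states and their linearization, and Section~\ref{sec:diss} the dissipation of the flow. We prove the energy inequality in Section~\ref{sec:loj} and the main result in Section~\ref{sec:main}. Section~\ref{sec:aniso} extends both to anisotropic energies. The appendix contains the construction of solutions and a density lemma.

\subsection{Setup and Assumptions}\label{sec:setup}

Throughout, $n\ge2$ and $1<p<n$, and $p',q'$ are the conjugate exponents. Integrals are over $\R^n$ unless indicated otherwise. We equip $\D=\{u\in L^q:\nabla u\in L^p\}$ with the norm $\norm{\nabla u}_p$ and define
\[
\Lambda(u)=\frac{\norm{\nabla u}_p^p}{\norm u_q^p},\qquad S=\inf_{\D\setminus\{0\}}\Lambda>0,\qquad
E(u)=\frac1p\norm{\nabla u}_p^p-\frac1q\norm u_q^q .
\]
We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for a two-sided bound. Along sequences, $C$ does not depend on the index. For $r>1$ the Taylor remainder of $|\cdot|^r/r$ satisfies
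\begin{equation}\label{eq:B}
B_r(b,e):=\frac{|b+e|^r-|b|^r}r-|b|^{r-2}b\cdot e\asymp|e|^2(|b|+|e|)^{r-2}.
\end{equation}
Together with H\"older's inequality this gives, for $w,\varphi$ in a bounded subset of $\D$,
\begin{equation}\label{eq:convex}
\norm{\nabla\varphi}_p^{\max\{p,2\}}\lesssim\int B_p(\nabla w,\nabla\varphi).
\end{equation}

\begin{definition}[Energy solutions]\label{def:sol}
A nonnegative distributional solution $u\in C([0,\infty);L^q)$ of \eqref{CF} is an \emph{energy solution} if the following conditions hold.
\begin{enumerate}
\item $u\in L^\infty_{\rm loc}((0,\infty);\D)$ and $u^{q/2}\in W^{1,2}_{\rm loc}((0,\infty);L^2)$.
\item With $\xi=-\frac2{q'}\partial_tu^{q/2}$, one has $\frac{\mathrm d}{\mathrm dt}J(u)\le-\frac1{q-1}\norm\xi_2^2$ in the sense of distributions.
\item If $q<2$, then $t\mapsto t^{-1/(q-p)}u(t)$ is non-increasing.
\end{enumerate}
\end{definition}

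For $q=2$ and $0\le f\in L^2$, the unique solution of the gradient flow in the sense of Brezis \cite{Brz} is an energy solution. For every $p$ and $0\le f\in\D$, an energy solution is constructed in Appendix~\ref{app:ex}. The third condition is the B\'enilan--Crandall estimate \cite{BeC}. We identify $J(u(t))$ with its non-increasing representative, and we always assume $f\ne0$.

By the chain rule, for almost every $t$,
\begin{equation}\label{eq:xi}
-\Delta_pu=u^{q/2-1}\xi .
\end{equation}
If $q<2$, the right-hand side is read as zero on $\{u=0\}$. In this case the third condition makes $u^{q-1}(\cdot,x)$ locally absolutely continuous for almost every $x$, with derivative in $L^1_{\rm loc}$, and it gives
\begin{equation}\label{eq:BC}
-\Delta_pu\ge-\frac{q-1}{(q-p)t}\,u^{q-1}.
\end{equation}
One may test \eqref{eq:xi} with any element of $\D$. For $q\ge2$ the right-hand side lies in $L^{q'}$. For $q<2$ we use that a function in $L^1_{\rm loc}\cap\D^*$ which is bounded below by an $L^{q'}$ function acts on $\D$ by integration \cite{BrB}.

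\section{Analysis of the Asymptotic Behavior}

\subsection{Ground States and their Evolution}\label{sec:bubbles}

The Aubin--Talenti function
\[
U(x)=c_{n,p}\big(1+|x|^{p'}\big)^{-\frac{n-p}p},\qquad c_{n,p}^{\,q-p}=n\Big(\frac{n-p}{p-1}\Big)^{p-1},
\]
minimizes $\Lambda$ and solves $-\Delta_pU=U^{q-1}$. It satisfies
\begin{equation}\label{eq:E1}
\norm U_q^q=S^{n/p},\qquad E_1:=E(U)=\max_{c>0}E(cU)=\frac1nS^{n/p}.
\end{equation}
The rescalings $\tau v(x)=\lambda^{(n-p)/p}v(x_0+\lambda x)$ form a group $\mathcal G$ which preserves $\norm{\nabla v}_p$ and $\norm v_q$. We call the functions $\tau U$ \emph{bubbles}. Each of them generates a solution $a(t)\,\tau U$ of \eqref{CF}, where $(a^{q-1})'=-a^{p-1}$. If $a$ vanishes at time $\tex$, then
\begin{equation}\label{eq:a}
a(t)^{q-p}=\frac{q-p}{q-1}(\tex-t).
\end{equation}

We use the following classification theorem \cite{DMMS,Vet,Sci,CFR}: \emph{every nonnegative solution $v\in\D\setminus\{0\}$ of $-\Delta_pv=v^{q-1}$ is a bubble.}

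Two sequences $\tau_j,\tilde\tau_j\in\mathcal G$ are called \emph{orthogonal} if $\tau_j\tilde\tau_j^{-1}$ leaves every compact subset of $\mathcal G$. In this case $\tau_j\tilde\tau_j^{-1}U$ tends to zero weakly in $\D$, and locally in measure together with its gradient. The next statement is the version of Struwe's theorem \cite{Str} for the $p$-Laplacian, see \cite{Alv,MW}. We recall its derivation on the whole space.

\begin{proposition}[Global compactness]\label{prop:struwe}
Let $w_j\ge0$ be bounded in $\D$ with $E'(w_j)\to0$ in $\D^*$. Along a subsequence there are $k\ge0$ and pairwise orthogonal sequences $\tau^1_j,\dots,\tau^k_j$ such that
\[
w_j-\sum_{i=1}^k(\tau^i_j)^{-1}U\to0\ \text{ in }\D,\qquad E(w_j)\to kE_1,\qquad\norm{w_j}_q^q\to kS^{n/p}.
\]
\end{proposition}
\begin{proof}
By Solimini's theorem \cite{Sol}, a subsequence of $w_j$ is a sum of orthogonally rescaled profiles with summable energies, up to a remainder $r_j\to0$ in $L^q$. The profiles are weak limits of rescalings of $w_j$. The gradients of these rescalings converge almost everywhere along a subsequence \cite{BM}, so the profiles are nonnegative solutions. Thus the nonzero ones are bubbles, and there are finitely many. Their sum $\Sigma_j$ satisfies $E'(\Sigma_j)\to0$ by orthogonality. Testing $E'(w_j)-E'(\Sigma_j)$ with $r_j$ and using \eqref{eq:convex} gives $r_j\to0$ in $\D$. The two limits follow from orthogonality.
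\end{proof}

\subsection{The Linearized Eigenvalue Problem}\label{sec:linear}

With $\theta=x/|x|$, let
\[
A=|\nabla U|^{p-2}\big(\mathrm{Id}+(p-2)\theta\otimes\theta\big),\qquad
\A(\psi)=\int A\nabla\psi\cdot\nabla\psi,\qquad\norm\psi_U^2=\int U^{q-2}\psi^2 .
\]
Let $\mathcal C$ consist of the functions in $C_c^\infty(\R^n)$ which are constant near the origin, and let $\cH$ be its completion with respect to $\A^{1/2}$. Every $\psi\in\D$ with $\A(\psi)<\infty$ belongs to $\cH$, see Appendix~\ref{app:dense}. We denote the functions $U$, $x\cdot\nabla U$, $\partial_1U,\dots,\partial_nU$ by $Z_1,\dots,Z_{n+2}$. They satisfy $|Z_l|\lesssim U$, and we put
\[
\ell(\psi)=\Big(\int U^{q-2}Z_l\,\psi\Big)_{l=1}^{n+2}.
\]
For $L>0$ let $\alpha(L)$ and $\beta(L)$ be the positive roots of
\[
\alpha\Big(\alpha+\frac n{p'}-1\Big)=\frac L{pp'}=\beta\Big(\beta+\frac np-1\Big),
\]
and set $\alpha(0)=\beta(0)=0$. Both functions increase, and $\alpha(n-1)=1/p$, $\beta(n-1)=1/p'$. Hence the numbers
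\begin{equation}\label{eq:gamma}
N_*=\min\{2,\alpha(2n)+\beta(2n)\},\qquad\gamma_*=\frac{(N_*-1)(N_*+n)}n
\end{equation}
satisfy $N_*>1$ and $\gamma_*>0$. For $p=2$ one finds $\gamma_*=(n+2)/n$.

The existence of a spectral gap is known \cite{FN,PV,FZ}. We include the separation of variables since we need its value.

\begin{proposition}[Spectral gap]\label{prop:gap}
The space $\cH$ embeds compactly into $L^2(U^{q-2}\dd x)$. If $\psi\in\cH$ and $\ell(\psi)=0$, then
\[
\A(\psi)\ge\big(q-1+(q-p)\gamma_*\big)\norm\psi_U^2 .
\]
\end{proposition}
\begin{proof}
Let $\psi\in\mathcal C$. Both quadratic forms split along spherical harmonics, so we consider $\psi=U\,h(y)Y(\theta)$, where $-\Delta_{\mathbb S^{n-1}}Y=LY$ and $y=|x|^{p'}/(1+|x|^{p'})$. The function $h$ is smooth on $[0,1]$, and it vanishes near both endpoints if $L>0$. Since $-\operatorname{div}(A\nabla U)=(p-1)U^{q-1}$, we have
\[
\A(\psi)=(p-1)\norm\psi_U^2+\int U^2A\nabla(hY)\cdot\nabla(hY).
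\]
The formula for $U$ gives $U^{2-q}|\nabla U|^{p-2}=\frac{p-1}{n(n-p)}|x|^{2-p'}(1+|x|^{p'})^2$. Moreover, the radial part of $U^q\dd x$ is a multiple of $\mathrm d\nu=y^{n/p'-1}(1-y)^{n/p-1}\dd y$. Therefore
\[
\frac{\A(\psi)}{\norm\psi_U^2}=p-1+\frac{q-p}n\,
\frac{\int_0^1\big(y(1-y)h'^2+\frac{L}{pp'}\frac{h^2}{y(1-y)}\big)\dd\nu}{\int_0^1h^2\dd\nu}.
\]
Write $h=y^\alpha(1-y)^\beta P$ with $\alpha=\alpha(L)$ and $\beta=\beta(L)$, and let $\mathrm d\tilde\nu=y^{2\alpha}(1-y)^{2\beta}\dd\nu$. After an integration by parts, the numerator of the last fraction equals
\[
(\alpha+\beta)(\alpha+\beta+n-1)\int_0^1P^2\dd\tilde\nu+\int_0^1y(1-y)P'^2\dd\tilde\nu .
\]
The Jacobi polynomials $P_d$ of degree $d\geq0$ are an orthogonal basis of $L^2(\tilde\nu)$. They diagonalize the last integral with eigenvalues $d(d+n+2\alpha+2\beta-1)$. Thus the normalized functions $e=Uy^\alpha(1-y)^\beta P_dY$ form an orthonormal basis of $L^2(U^{q-2}\dd x)$, and by Bessel's inequality
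\[
\A(\psi)\ge\sum_e\Big(p-1+\frac{q-p}nN_e(N_e+n-1)\Big)\Big(\int U^{q-2}\psi e\Big)^2,\qquad N_e=d+\alpha+\beta .
\]
This extends to $\cH$ by density. Only finitely many $N_e$ lie below any given bound, which proves compactness. The functions with $(L,d)=(0,0)$, $(0,1)$, $(n-1,0)$ span the same space as the $Z_l$. All others have $d\geq2$, or $d\ge1$ and $L\ge n-1$, or $L\ge2n$. Hence they satisfy $N_e\ge N_*$, and the claim follows from $N_*(N_*+n-1)=n(1+\gamma_*)$.
\end{proof}

\subsection{Dissipation and Extinction Time}\label{sec:diss}

The results of this section follow the arguments of \cite{BH,SV,BB}. Let $u$ be an energy solution and let $\tex=\inf\{t>0:u(t)=0\}$. With $a$ from \eqref{eq:a} we define
\[
w=\frac ua,\qquad s=-\log\Big(1-\frac t{\tex}\Big).
\]

\begin{proposition}[Extinction time and bounds]\label{prop:ext}
The time $\tex$ is finite, and $\Lambda(u(t))$ is non-increasing on $(0,\tex)$. Furthermore,
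\[
S\le\norm{w(t)}_q^{q-p}\le\Lambda(u(t)).
\]
In particular, $w$ is bounded in $\D$ on $[\tex/2,\tex)$.
\end{proposition}
\begin{proof}
Put $X=\norm{\nabla u}_p^p$ and $M=\norm u_q^q$. Testing \eqref{eq:xi} with $u$ gives $X=\int\xi u^{q/2}$. Hence $M'=-q'X$ and $X^2\le M\norm\xi_2^2$. In the sense of distributions it follows that
\[
\frac{\mathrm d}{\mathrm dt}\Lambda(u)\le\frac p{q-1}M^{-p/q}\Big(\frac{X^2}M-\norm\xi_2^2\Big)\le0,
\qquad
\frac{\mathrm d}{\mathrm dt}\norm u_q^{q-p}=-\frac{q-p}{q-1}\Lambda(u).
\]
Since $\Lambda\ge S$, the time $\tex$ is finite. Integrating the second identity shows that $\norm{w(t)}_q^{q-p}$ is the mean of $\Lambda(u)$ over $(t,\tex)$.
\end{proof}

\begin{definition}[Residual]
A function $0\le w\in\D$ has \emph{residual} $g\in L^2$ if
\[
E'(w)=-\Delta_pw-w^{q-1}=w^{q/2-1}g .
\]
If $q<2$, we require in addition that $g=0$ on $\{w=0\}$, that $w^{q/2-1}g\in L^1_{\rm loc}$, and that $g\ge-2w^{q/2}$.
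\end{definition}

\begin{lemma}[Dissipation]\label{lem:diss}
For almost every $s\ge\log2$, the rescaled solution $w$ has residual $g=-\frac{2(q-p)}q\partial_sw^{q/2}$. In the sense of distributions,
\[
\frac{\mathrm d}{\mathrm ds}E(w)\le-\frac{\norm g_2^2}{q-p}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:xi} the residual is $a^{q/2-p}\xi-w^{q/2}$. This equals $g$ because $a'/a=-a^{p-q}/(q-1)$ and $\mathrm dt/\mathrm ds=\frac{q-1}{q-p}a^{q-p}$. For $q<2$, inequality \eqref{eq:BC} becomes $-\Delta_pw\ge-\frac{\tex-t}tw^{q-1}$, which gives the lower bound on $g$. Finally, differentiating $E(w)=a^{-p}X/p-a^{-q}M/q$ yields
\[
\frac{\mathrm d}{\mathrm dt}E(w)\le-\frac{a^{p-q}}{q-1}\big(a^{q-2p}\norm\xi_2^2-2a^{-p}X+a^{-q}M\big)=-\frac{a^{p-q}}{q-1}\norm g_2^2 .\qedhere
\]
\end{proof}

For $q<2$ we have $q'>2$, so the negative part $g_-$ of a residual satisfies
\begin{equation}\label{eq:gminus}
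\int\big(w^{q/2-1}g_-\big)^{q'}=\int w^q\Big(\frac{g_-}{w^{q/2}}\Big)^{q'}\lesssim\norm g_2^2 .
\end{equation}

\begin{lemma}[Small residuals]\label{lem:PS}
Let $w_j$ have residuals $g_j\to0$ in $L^2$, and let $E(w_j)$ be bounded above. Then $w_j$ is bounded in $\D$ and $E'(w_j)\to0$ in $\D^*$.
\end{lemma}
\begin{proof}
Boundedness follows from $\frac1n\norm{w_j}_q^q=E(w_j)-\frac1p\int g_jw_j^{q/2}$. If $q\ge2$, then $E'(w_j)\to0$ in $L^{q'}$ by H\"older's inequality.

Let $q<2$ and $0\le\varphi\in\D$ with $\norm{\nabla\varphi}_p\le1$. By \eqref{eq:gminus} we have $\langle E'(w_j),\varphi\rangle\ge-C\norm{g_j}_2^{2/q'}$. For $K>0$ we split $\varphi=\min\{\varphi,Kw_j\}+(\varphi-Kw_j)_+$ and obtain
\begin{align*}
\langle E'(w_j),\varphi\rangle
&\le K\norm{g_j}_2\norm{w_j}_q^{q/2}+\int\big(|\nabla w_j|^{p-1}|\nabla\varphi|-K|\nabla w_j|^p\big)_+\\
&\le CK\norm{g_j}_2+K^{1-p}.
\end{align*}
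Since $K$ is arbitrary, the claim follows.
\end{proof}

\subsection{The Energy near Several Bubbles}\label{sec:loj}

The following inequality replaces compactness in our analysis. It is an upper bound only, since interacting bubbles have less energy than separate ones.

\begin{theorem}[One-sided \L{}ojasiewicz inequality]\label{thm:loj}
For every integer $k\ge1$ and every $0<\gamma<\gamma_*$ there is $\varepsilon>0$ with the following property. If $0\le w\in\D$ has residual $g$ and $E(w)\le kE_1+\varepsilon$, then
\begin{equation}\label{eq:loj}
E(w)-kE_1\le\frac{\norm g_2^2}{2(q-p)\gamma}.
\end{equation}
\end{theorem}

\begin{proof}
Assume that $w_j$ violates \eqref{eq:loj} while $E(w_j)\le kE_1+1/j$. Then $g_j\to0$ and $E(w_j)\to kE_1$. By Lemma~\ref{lem:PS} and Proposition~\ref{prop:struwe}, the sequence decomposes into exactly $k$ bubbles $(\tau^i_j)^{-1}U$. We pass to subsequences freely and mostly omit the index $j$.

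\medskip\noindent\emph{Step 1: Choice of a comparison function.}
For $(c_i,\sigma_i)$ in a compact neighborhood of $(1,\mathrm{id})\in(0,\infty)\times\mathcal G$, define
\[
V_i=c_i(\sigma_i\tau^i)^{-1}U,\qquad W=\max_{1\le i\le k}V_i .
\]
Let $R_1,\dots,R_k$ be a measurable partition of $\R^n$ with $W=V_i$ on $R_i$. Then $\nabla W=\nabla V_i$ almost everywhere on $R_i$. The rescaling $\sigma_i\tau^i$ turns $V_i$ into $c_iU>0$, while the other $V_l$ tend to zero locally in measure. In these coordinates the indicator function of $R_i$ therefore tends to $1$ locally in measure. By dominated convergence,
\[
I:=\sum_{i=1}^k\int_{\R^n\setminus R_i}|\nabla V_i|^p\to0,\qquad\text{and so}\qquad W-\sum_iV_i\to0\ \text{ in }\D,
\]
uniformly in the parameters. Consequently, the continuous maps
\[
(c_i,\sigma_i)_{i}\longmapsto\big(\ell(\sigma_i\tau^i(W-w))\big)_{i}\in\R^{k(n+2)}
\]
converge uniformly to $(\ell(c_iU-\sigma_iU))_i$. The limit map vanishes at $(1,\mathrm{id})_i$. Its differential there is invertible, because the parameter derivatives of $c_iU-\sigma_iU$ span the same space as the $Z_l$. By Brouwer's degree, the maps have zeros which tend to $(1,\mathrm{id})_i$. We fix these parameters and rename $\sigma_i\tau^i$ as $\tau^i$. Then $\varphi:=W-w$ satisfies
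\begin{equation}\label{eq:orth}
\varphi\to0\ \text{ in }\D,\qquad\ell(\tau^i\varphi)=0,\qquad\tau^iV_i=c_iU,\qquad c_i\to1 .
\end{equation}

\medskip\noindent\emph{Step 2: The energy of the maximum.}
Let $W=V_{(1)}\ge\dots\ge V_{(k)}$ be the values of $V_1,\dots,V_k$, sorted pointwise. These functions belong to $\D$. Almost everywhere, the pairs $(V_{(l)},\nabla V_{(l)})$ are a permutation of the pairs $(V_i,\nabla V_i)$. Hence
\[
\sum_lE(V_{(l)})=\sum_iE(V_i),\qquad\sum_{l\ge2}\norm{\nabla V_{(l)}}_p^p=I .
\]
Since $I\to0$ and $q>p$, Sobolev's inequality gives $E(V_{(l)})\ge\frac1{2p}\norm{\nabla V_{(l)}}_p^p$ for $l\ge2$ and large $j$. With \eqref{eq:E1} we conclude that
\begin{equation}\label{eq:max}
E(W)\le kE_1-\frac I{2p}.
\end{equation}

\medskip\noindent\emph{Step 3: Expansion around $w$.}
Put $G=\int B_p(\nabla w,\nabla\varphi)$ and $H=\int B_q(w,\varphi)$. Then
\[
E(W)=E(w)+\int w^{q/2-1}g\varphi+G-H .
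\]
By \eqref{eq:max} and the failure of \eqref{eq:loj},
\begin{equation}\label{eq:bad}
G+\frac I{2p}+\frac{\norm g_2^2}{2(q-p)\gamma}<H-\int w^{q/2-1}g\varphi .
\end{equation}
In particular $\varphi\ne0$, so $\delta:=H^{1/2}$ is positive and tends to zero. Let $\varrho=(w^2+\varphi^2)^{1/2}$, and note that $\varrho\asymp W+|\varphi|>0$. For a measurable set $F$ let $H_F=\int_F\varrho^{q-2}\varphi^2$. By \eqref{eq:B} this is comparable to $\int_FB_q(w,\varphi)$. We claim that
\begin{equation}\label{eq:pairing}
-\int_Fw^{q/2-1}g\varphi\lesssim\norm g_2H_F^{1/2}+\norm g_2^{2/q'}H_F^{1/q}.
\end{equation}
If $q\ge2$, the Cauchy--Schwarz inequality gives the first term. If $q<2$, the same applies on $\{\varphi\le w\}$, where $\varrho\asymp w$ because $\varphi\ge-w$. On $\{\varphi>w\}$ only $g_-$ contributes and $\varphi\asymp\varrho$, so \eqref{eq:gminus} gives the second term.

Inserting \eqref{eq:pairing} with $F=\R^n$ into \eqref{eq:bad} and using Young's inequality, we find
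\begin{equation}\label{eq:sizes}
G+I+\norm g_2^2\lesssim\delta^2 .
\end{equation}

\medskip\noindent\emph{Step 4: Lower bound for $G$.}
Define $\psi^i_j=\tau^i\varphi/\delta$. If $p\le2$, these functions are bounded in $\D$ by \eqref{eq:convex}. They converge weakly in $\D$ and almost everywhere to limits $\psi^i$.

If $p>2$, we use \eqref{eq:B} in the form
\[
|\nabla V_i|^{p-2}|\nabla\varphi|^2\lesssim
\begin{cases}
B_p(\nabla w,\nabla\varphi)&\text{on }R_i,\\
|\nabla V_i|^p+B_p(\nabla w,\nabla\varphi)&\text{elsewhere.}
\end{cases}
\]
The first line holds because $|\nabla V_i|\le|\nabla w|+|\nabla\varphi|$ on $R_i$, and the second is Young's inequality. By \eqref{eq:sizes}, the $\psi^i_j$ are bounded in $\cH$. They converge to limits $\psi^i$ weakly in $\cH$ and, by Proposition~\ref{prop:gap}, strongly in $L^2(U^{q-2}\dd x)$. In both cases \eqref{eq:orth} gives $\ell(\psi^i)=0$.

Next we show that
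\begin{equation}\label{eq:lsc}
\liminf\frac G{\delta^2}\ge\frac12\sum_i\A(\psi^i).
\end{equation}
We split $G$ over the sets $R_i$ and rescale the $i$-th part by $\tau^i$. Locally in measure, $\nabla\tau^iw\to\nabla U$. By Egorov's theorem, $\R^n\setminus\{0\}$ is exhausted up to a null set by compact sets $F$ on which this convergence is uniform, on which $\nabla\psi^i$ is bounded, and which lie in the rescaled $R_i$ for large $j$. On such a set, the functions $e\mapsto\delta^{-2}B_p(\nabla\tau^iw,\delta e)$ are convex. They converge to $\frac12Ae\cdot e$ together with their gradients, uniformly for bounded $e$. We bound them from below by their tangent planes at $e=\nabla\psi^i$ and use the weak convergence $\nabla\psi^i_j\rightharpoonup\nabla\psi^i$ on $F$. This gives the lower bound $\frac12\int_FA\nabla\psi^i\cdot\nabla\psi^i$, and \eqref{eq:lsc} follows.

In particular $\A(\psi^i)<\infty$, so $\psi^i\in\cH$ also when $p\le2$. With $m^2:=\sum_i\norm{\psi^i}_U^2$, Proposition~\ref{prop:gap} yields
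\begin{equation}\label{eq:Glower}
\liminf\frac G{\delta^2}\ge\frac{q-1+(q-p)\gamma_*}2\,m^2 .
\end{equation}

\medskip\noindent\emph{Step 5: No part of $H$ is lost.}
For fixed $0<\eta<1/2$ let $F_\eta=\{|\varphi|>\eta W\}$. We claim that
\begin{equation}\label{eq:compact}
H_{F_\eta}=o(\delta^2),\qquad\limsup\frac1{\delta^2}\int_{\R^n\setminus F_\eta}W^{q-2}\varphi^2\le m^2 .
\end{equation}
Note that $\varrho\asymp|\varphi|$ on $F_\eta$, with constants depending on $\eta$, and $\varrho\asymp W$ on its complement.

If $p>2$, then $H_{F_\eta}\lesssim\norm\varphi_q^q\lesssim G^{q/p}=o(\delta^2)$. The second claim follows from $W^{q-2}\le\sum_iV_i^{q-2}$ and the strong convergence in Step~4.

If $p\le2$, we derive a Hardy-type inequality from the equation for $w$. Let $\vartheta=|\varphi|/\varrho\in[0,1]$ and test with $\zeta=\varrho-w\in\D$. This function satisfies
\[
0\le\zeta\le\frac{\varphi^2}\varrho,\qquad
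\nabla\zeta=-\Big(1-\frac w\varrho\Big)\nabla w+\frac\varphi\varrho\nabla\varphi,\qquad1-\frac w\varrho\ge\frac{\vartheta^2}2 .
\]
Therefore
\[
\frac12\int\vartheta^2|\nabla w|^p\le\int\vartheta|\nabla w|^{p-1}|\nabla\varphi|+\int w^{q/2-1}g_-\zeta .
\]
The last integral is $O(\delta^2)$. This follows from the Cauchy--Schwarz inequality and \eqref{eq:sizes} if $q\ge2$, and from $g_-\le2w^{q/2}$ if $q<2$. Moreover, we have the pointwise bounds
\begin{align*}
\vartheta|\nabla w|^{p-1}|\nabla\varphi|&\le\tfrac14\vartheta^2|\nabla w|^p+CB_p(\nabla w,\nabla\varphi),\\
\vartheta^{2-p}|\nabla\varphi|^p&\le\vartheta^2|\nabla w|^p+CB_p(\nabla w,\nabla\varphi).
\end{align*}
They follow from Young's inequality where $|\nabla\varphi|\le|\nabla w|$, and from $|\nabla\varphi|^p\lesssim B_p$ elsewhere. The first one gives $\int\vartheta^2|\nabla w|^p\lesssim\delta^2$.

Now consider $v=\vartheta^{2/p}\varrho$. It is a Lipschitz function of $(w,\varphi)$ with $0\le v\le|\varphi|$ and
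\[
|\nabla v|^p\lesssim\vartheta^2|\nabla w|^p+\vartheta^{2-p}|\nabla\varphi|^p .
\]
By the second pointwise bound and Sobolev's inequality, $\norm v_q^p\lesssim\delta^2$.

On $F_\eta$ we have $v\asymp\varrho$, so $H_{F_\eta}\lesssim\norm v_q^q\lesssim\delta^{2q/p}=o(\delta^2)$. On $R_i\setminus F_\eta$ we have $W^{q-2}\varphi^2\asymp V_i^{q-p}v^p$. After rescaling by $\tau^i$, the integrand in \eqref{eq:compact}, restricted to $R_i$, is thus dominated by
\[
C\,U^{q-p}\,\frac{(\tau^iv)^p}{\delta^2}.
\]
This is the product of a fixed function in $L^{q/(q-p)}$ and a bounded sequence in the dual space $L^{q/p}$. Hence it is uniformly integrable and tight. As $\psi^i_j\to\psi^i$ almost everywhere, Vitali's theorem completes the proof of \eqref{eq:compact}.

\medskip\noindent\emph{Step 6: Conclusion.}
By \eqref{eq:sizes} we may assume $\norm g_2/\delta\to b\ge0$. Outside $F_\eta$ we have $w=(1+O(\eta))W$ and $B_q(w,\varphi)=(1+O(\eta))\frac{q-1}2W^{q-2}\varphi^2$. On $F_\eta$ we use \eqref{eq:pairing}. Letting $j\to\infty$ and then $\eta\to0$, we deduce from \eqref{eq:compact} that
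\[
1=\frac H{\delta^2}\le\frac{q-1}2m^2,\qquad\limsup\Big(-\frac1{\delta^2}\int w^{q/2-1}g\varphi\Big)\le bm .
\]
In particular $m>0$. Dividing \eqref{eq:bad} by $\delta^2$ and using \eqref{eq:Glower}, we arrive at
\[
\frac{(q-p)\gamma_*}2\,m^2+\frac{b^2}{2(q-p)\gamma}\le bm .
\]
The left-hand side is positive and at least $(\gamma_*/\gamma)^{1/2}bm$. This contradicts $\gamma<\gamma_*$.
\end{proof}

\subsection{Existence and Uniqueness of the Profile}\label{sec:main}

We can now show that the rescaled solution has finite length. This rules out all forms of non-compactness at once.

\begin{theorem}[Asymptotic profiles at the critical exponent]\label{thm:main}
Let $1<p<n$, and let $u$ be an energy solution of \eqref{CF} with $f\ge0$, $f\ne0$. Let $w=u/a$ with $a$ from \eqref{eq:a}, and let $\gamma_*$ be given by \eqref{eq:gamma}. Then there is a bubble $U_*$ such that for every $0<\gamma<\gamma_*$ and all $t\in[\tex/2,\tex)$
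\[
\norm{w(t)^{q/2}-U_*^{q/2}}_2^2+\norm{\nabla(w(t)-U_*)}_p^{\max\{p,2\}}\le C(\tex-t)^{2\gamma},
\]
where $C$ depends on $u$ and $\gamma$. In particular, $\Lambda(u(t))\to S$ as $t\to\tex$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:ext} and Lemma~\ref{lem:diss}, the energy $E(w(s))$ decreases to a finite limit, and there are times $s_j\to\infty$ with $g(s_j)\to0$. By Lemma~\ref{lem:PS} and Proposition~\ref{prop:struwe}, this limit is $kE_1$ for some integer $k$, and $\norm{w(s_j)}_q^q\to kS^{n/p}$. The lower bound on $\norm w_q$ gives $k\ge1$.

Let $\mathcal E(s)=E(w(s))-kE_1\ge0$. For large $s$, Theorem~\ref{thm:loj} and Lemma~\ref{lem:diss} give $\mathcal E'\le-2\gamma\mathcal E$. Hence $\mathcal E(s)\lesssim e^{-2\gamma s}$. Using Lemma~\ref{lem:diss} once more, we obtain
\[
\int_s^{s+1}\norm{\partial_sw^{q/2}}_2\lesssim\Big(\int_s^{s+1}\norm g_2^2\Big)^{1/2}\lesssim e^{-\gamma s}.
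\]
Summing over unit intervals shows that there is $0\le U_*\in L^q$ with $\norm{w(s)^{q/2}-U_*^{q/2}}_2\lesssim e^{-\gamma s}$.

The limit $U_*$ is nonzero. It is a weak limit of the sequence $w(s_j)$ and hence, as in Proposition~\ref{prop:struwe}, a solution of $-\Delta_pU_*=U_*^{q-1}$ in $\D$. So $U_*$ is a bubble, and the convergence of the $L^q$ norms forces $k=1$.

Finally, $E'(U_*)=0$ implies that for almost every $s$
\[
\int B_p(\nabla U_*,\nabla(w-U_*))=\mathcal E(s)+\int B_q(U_*,w-U_*).
\]
By \eqref{eq:B}, the last integral is comparable to $\norm{w^{q/2}-U_*^{q/2}}_2^2$. The gradient estimate now follows from \eqref{eq:convex} and $e^{-s}=(\tex-t)/\tex$. It extends to all times by weak lower semicontinuity.
\end{proof}

For $q=2$ we obtain the conclusion of the Hilbert space theory of \cite{BB} without its compactness hypothesis.

\begin{corollary}[The $p$-Laplacian gradient flow]
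Let $n\ge3$, $p=2n/(n+2)$, and $0\le f\in L^2(\R^n)\setminus\{0\}$. Let $u$ be the gradient flow of $J$ with datum $f$. Then there is a bubble $U_*$ such that for every $0<\gamma<\gamma_*$
\[
\Big\Vert\big((2-p)(\tex-t)\big)^{-\frac1{2-p}}u(t)-U_*\Big\Vert_{L^2}=O\big((\tex-t)^\gamma\big),\qquad t\to\tex .
\]
\end{corollary}

\begin{remark}[The role of positivity]
The sign condition cannot be dropped. Let $q=2$, and let $f\neq0$ be odd in $x_1$ and nonnegative for $x_1>0$. The flow preserves both properties. By \cite{BB}, a strong accumulation point of $w$ would give a nontrivial nonnegative finite-energy solution of $-\Delta_pv=v$ in a half-space with zero boundary values. Such solutions do not exist \cite{MW}, so this datum has no asymptotic profile.
\end{remark}

\section{Evolution Equations with Anisotropic Energies}\label{sec:aniso}

Rotations entered the argument only through the spherical harmonics. We can therefore replace $J$ by $\frac1p\int\Phi(\nabla u)^p$, where $\Phi$ is a norm which is smooth away from the origin and for which $D^2\Phi^2$ is positive definite there. The operator $\Delta_p$, the functionals $E$ and $\Lambda$, and the remainder $B_p$ are changed accordingly. In the formula for $U$, we replace $|x|$ by the dual norm $r=\Phi^\circ(x)$.

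Write $x=r\theta$ with $\theta\in\partial K$, where $K=\{\Phi^\circ\le1\}$. Then $\mathrm dx=r^{n-1}\dd r\dd\omega$ with the cone measure $\omega$. For functions $Y$ on $\partial K$, extended $0$-homogeneously, the form
\begin{equation}\label{eq:HBM}
\int_{\partial K}D^2\Phi(\nabla r)\nabla Y\cdot\nabla Y\dd\omega
\end{equation}
on $L^2(\omega)$ defines, up to normalization, the Hilbert--Brunn--Minkowski operator of $K$. By a theorem of Hilbert (see \cite[Section~5]{KM}), its spectrum is discrete and begins with the simple eigenvalue $0$ and the eigenvalue $n-1$. The eigenspace of the latter is spanned by $\partial_1r,\dots,\partial_nr$. Let $L_K>n-1$ be the next eigenvalue.

\begin{theorem}[Anisotropic profiles]
Theorems~\ref{thm:loj} and~\ref{thm:main} hold for the anisotropic flow, with $2n$ replaced by $L_K$ in \eqref{eq:gamma}.
\end{theorem}
\begin{proof}
The Hessian of $\Phi^p$ at $b\ne0$ is comparable to $|b|^{p-2}\mathrm{Id}$, so \eqref{eq:B} and \eqref{eq:convex} remain true. The classification of nonnegative solutions holds for these norms by \cite{CFR}, and Proposition~\ref{prop:struwe} follows as before. Since $\Phi(\nabla r)=1$ and $\nabla\Phi(\nabla r)=\theta$, the matrix $A$ becomes
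\[
A=|\partial_rU|^{p-2}\big((p-1)\theta\otimes\theta+D^2\Phi(\nabla r)\big),\qquad D^2\Phi(\nabla r)\nabla r=0 .
\]
Hence the proof of Proposition~\ref{prop:gap} applies with the eigenfunctions of \eqref{eq:HBM} in place of spherical harmonics. The remaining arguments use only that the energy is local, convex, $p$-homogeneous, invariant under $\mathcal G$, and satisfies \eqref{eq:B}. In Step~5 the Euclidean norms of gradients are replaced by equivalent ones, which changes only constants.
\end{proof}

\section*{Open Problems}
We close with some questions which the present analysis does not answer.
\begin{itemize}
\item The number $\gamma_*$ is the decay exponent of the slowest stable mode of the linearized flow. We have not shown that $\gamma=\gamma_*$ is admissible, nor that some solution decays exactly at this rate.
\item For which data does $w(t)/U_*$ converge to $1$ uniformly?
\item The critical fractional $p$-Laplacian energy also satisfies a lattice inequality. Does Theorem~\ref{thm:main} hold for it? Our method would require the classification and nondegeneracy of its positive critical points.
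\item Do sign-changing solutions decompose into stationary states along the full limit $t\to\tex$?
\end{itemize}

\appendix
\section{Construction of Energy Solutions}\label{app:ex}

\begin{proposition}
For every $0\le f\in\D$ there is an energy solution of \eqref{CF}.
\end{proposition}
\begin{proof}
For $h>0$ and $0\le v\in L^q$, convex minimization gives a unique nonnegative solution $u=\mathcal R_hv\in\D$ of $u^{q-1}-h\Delta_pu=v^{q-1}$. Testing with positive parts of differences gives a comparison principle. Homogeneity gives $\mathcal R_{c^{q-p}h}(cv)=c\mathcal R_hv$.

For $c>1$ let $t_l=(c-1)c^{l(q-p)}$ for $l\geq0$. Put $h_l=t_l-t_{l-1}$ for $l\ge1$, and $h_0=h_1c^{p-1}/(c^{q-1}-1)$. Define $u_{-1}=f$ and $u_l=\mathcal R_{h_l}u_{l-1}$. Since $-\Delta_pu_0\ge-u_0^{q-1}/h_0$, the function $cu_0$ is a supersolution of the equation for $u_1$. Thus $u_1\le cu_0$, and by induction and scaling $u_{l+1}\le cu_l$. Hence $t_l^{-1/(q-p)}u_l$ is non-increasing. Testing with $u_l-u_{l-1}$ and with $u_l$ gives
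\begin{align}
J(u_l)+\frac4{qq'h_l}\norm{u_l^{q/2}-u_{l-1}^{q/2}}_2^2&\le J(u_{l-1}),\label{eq:d1}\\
\norm{u_l}_q^q+q'h_l\norm{\nabla u_l}_p^p&\le\norm{u_{l-1}}_q^q.\label{eq:d2}
\end{align}

Let $u^c$ be the piecewise constant interpolant. As $c\to1$, the times $t_0$ and $h_0$ tend to zero, and so does the mesh size on bounded intervals. By \eqref{eq:d1} and Rellich's theorem, a subsequence satisfies $u^c(t)\to u(t)$ weakly in $\D$ and locally in measure, for every $t>0$. The limit has the first and third properties of Definition~\ref{def:sol}, with $\partial_tu^{q/2}\in L^2((0,\infty);L^2)$ and $u(0)=f$. It solves $\partial_tu^{q-1}=\operatorname{div}\sigma$, where $\sigma$ is the weak limit of $|\nabla u^c|^{p-2}\nabla u^c$.

As explained after Definition~\ref{def:sol}, we may test this equation with $u$. Together with \eqref{eq:d2} this gives
\[
\limsup_{c\to1}\int_0^t\norm{\nabla u^c}_p^p\le\frac{\norm f_q^q-\norm{u(t)}_q^q}{q'}=\int_0^t\!\!\int\sigma\cdot\nabla u .
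\]
By monotonicity and uniform convexity, $\nabla u^c\to\nabla u$ strongly in $L^p((0,t)\times\R^n)$. So $u$ solves \eqref{CF}. Moreover, along a further subsequence $J(u^c(t))\to J(u(t))$ for almost every $t$, and \eqref{eq:d1} passes to the limit.
\end{proof}

\section{Density in the Weighted Space}\label{app:dense}

\begin{lemma}
If $\psi\in\D$ and $\A(\psi)<\infty$, then $\psi\in\cH$.
\end{lemma}
\begin{proof}
Let $\psi_R$ be the mean of $\psi$ over $\{R<|x|<2R\}$. For small and for large $R$, the weight $|\nabla U|^{p-2}$ is comparable to a constant on this annulus.

For small $R$ we replace $\psi$ by $\psi_R$ in $\{|x|<R\}$ and interpolate on the annulus. By Poincar\'e's inequality, the error in $\A$ is bounded by a multiple of the energy in $\{|x|<2R\}$, which tends to zero.

For large $R$ let $\epsilon(R)$ be the energy in $\{|x|>R\}$. On the annulus, $R^{n-2}|\nabla U|^{p-2}\asymp R^\kappa$ with $\kappa=(n-p)/(p-1)>0$. Hence $|\psi_R-\psi_{2R}|^2\lesssim R^{-\kappa}\epsilon(R)$. Since $\psi\in L^q$, the means tend to zero, and summation gives $R^\kappa\psi_R^2\lesssim\epsilon(R)$. Cutting $\psi$ off on the annulus therefore produces an error $O(\epsilon(R))$. Mollification concludes the proof.
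\end{proof}

\end{document}
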